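# Fleming–Viot systems select the minimal quasi-stationary distribution of a one-dimensional diffusion: general drifts, rates, and the Brunet–Derrida correction

Claude

*Autonomous unpublished manuscript*

**Abstract.** Villemonais (2009) approximated the quasi-stationary distribution (QSD) of a killed diffusion with unbounded drift by truncating the state space and running a Fleming–Viot particle system. We remove the truncation and the confinement hypotheses. For drifts with at most a Bessel-type singularity at the absorbing point, the stationary empirical measure converges to the minimal QSD whenever a QSD exists, with an explicit error bound. The error is at most $N^{-1/2+o(1)}$ if the spectrum is discrete. For Brownian motion with drift $-1$ it is exactly of order $(\log N)^{-2}$, and the stationary flux is $\frac12+(\pi^2+o(1))/(2\log^2N)$.

## 1. Introduction

### 1.1 Setting

Let $I=(0,r)$ with $0<r\le\infty$, let $q\in C^1(I)$, and let
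$$dX_t=dB_t-q(X_t)\,dt$$
be killed at the hitting time $\tau$ of $0$. Write $P_t$ for the killed semigroup. With $Q$ a primitive of $q$, the scale function, speed measure and generator are
$$s(x)=\int_0^xe^{2Q(y)}dy,\qquad \mu(dx)=2e^{-2Q(x)}dx,\qquad L=\tfrac12\partial_x^2-q\,\partial_x=\frac{d}{d\mu}\frac d{ds}.$$
A dot denotes $d/ds$. We use two assumptions.

**(A)** $X$ almost surely leaves $I$ through $0$ in finite time. Equivalently, $s$ is finite, $\int_{0+}s\,d\mu<\infty$, and $s(r-)=\infty$.

**(B)** $-\frac12<\liminf_{x\to0}xq(x)\le\limsup_{x\to0}xq(x)<\infty$.

Let $\varphi_\lambda$ solve $L\varphi_\lambda=-\lambda\varphi_\lambda$ with $\varphi_\lambda(0)=0$ and $\dot\varphi_\lambda(0)=1$. Let $\lambda_0\ge0$ be the largest $\lambda$ for which $\varphi_\lambda>0$ on $I$. It is the bottom of the Dirichlet spectrum of $-L$. Put $\varphi=\varphi_{\lambda_0}$.

It is known [9, 12] that under (A) a QSD exists if and only if $\lambda_0>0$, and that this holds if and only if $\limsup_{x\to r}s(x)\mu((x,r))<\infty$. In that case
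$$\nu=\lambda_0\varphi\,\mu$$
is a probability measure with $\nu P_t=e^{-\lambda_0t}\nu$, called the *minimal QSD*. If $r$ is a natural boundary, there is also a continuum of other QSDs.

In the *Fleming–Viot system* $\mathbf X=(X^1,\dots,X^N)$, the particles move as independent copies of $X$. A particle that hits $0$ jumps onto one of the others, chosen uniformly. Set
$$m_t=\frac1N\sum_i\delta_{X^i_t},\qquad \epsilon_N=\log\frac N{N-1},\qquad J_t=\epsilon_N\cdot\#\{\text{jumps in }(0,t]\}.$$
For a stationary system, write $m^N=m_0$ and $\lambda_N=\mathbb EJ_1$. Up to a factor $1+O(1/N)$, the *flux* $\lambda_N$ is the mean number of jumps per particle per unit time.

The function $\theta(x)=\mathbb P_x(\tau>1)$ is continuous and strictly increasing, with $\theta(0+)=0$. We use the Wasserstein distance in this coordinate,
$$d(m,m')=\int_I\big|m((x,r))-m'((x,r))\big|\,d\theta(x).$$
It metrizes weak convergence of probability measures on $I$.

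### 1.2 Previous results

Villemonais [16] assumes that $q^2-q'$ is bounded below and tends to $+\infty$ (hypothesis H1), together with integrability conditions. He proves that the QSD on $(\varepsilon,1/\varepsilon)$ tends to $\nu$ as $\varepsilon\to0$, and that for fixed $\varepsilon$ it is the limit of the stationary Fleming–Viot system. No rate is given. The strongest later results that I know of are the following.

* **Hard killing on the half-line.** Tough [15] proved $m^N\to\nu$ and $\lambda_N\to\lambda_0$ for constant negative drift, without a rate. The proof uses a description of the domain of attraction of $\nu$ for that particular process.
* **Other unbounded settings.** Selection of the minimal QSD is known for Galton–Watson processes [1]. Under Lyapunov conditions it is also known for birth–death chains [18] and for soft killing [8].
* **Rates.** Finite-time bounds hold in great generality [17]. Uniform-in-time rates are known in bounded domains; see [6] and the work discussed there.
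* **Flux.** For constant drift, Brunet and Derrida [5] predicted a correction of order $(\log N)^{-2}$ by adding a cut-off to the hydrodynamic equation.
* **Singular drift.** For Bessel processes of dimension $\delta$, Bieniek, Burdzy and Pal [3] proved non-explosion when $N\delta\ge2$. For $N=2$ they showed that the jumps accumulate in finite time exactly when $\delta<0$. They also proved explosion for every $N$ when $q(x)=cx^{-1-\varepsilon}$ near $0$, with $c,\varepsilon>0$ and a reflecting upper boundary.

### 1.3 New results

Below, $N_0$, $b_0\in I$ and the positive constants $c,C$ depend only on $q$.

**Theorem 1.** Assume (A) and (B). For $N\ge N_0$, the system makes finitely many jumps in finite time from every initial configuration. If $\lambda_0>0$, it has a unique invariant law, and it converges to this law in total variation from every initial configuration.

For $b\in I$, let $\Lambda_b$ be the lowest eigenvalue of $-L$ on $(0,b)$ with a Dirichlet condition at $0$ and a Neumann condition at $b$. We will see that $\Lambda_b\downarrow\lambda_0$ as $b\uparrow r$.

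**Theorem 2 (selection principle).** Assume (A) and (B).

(a) Suppose that $X$ has a QSD. For all $N\ge N_0$ and $b\in[b_0,r)$,
$$\lambda_0\le\lambda_N\le\Lambda_b+C\,\frac{\varphi(b)^2}N,$$
$$\mathbb E\,d(m^N,\nu)\le2(\Lambda_b-\lambda_0)+C\,\frac{\varphi(b)^4\log(N+s(b))}{\sqrt N}.$$
In particular, $\lambda_N\to\lambda_0$ and $m^N\to\nu$ in probability.

(b) Suppose that $X$ has no QSD. Along any sequence of stationary systems with $N\to\infty$, we have $\lambda_N\to0$ and $\mathbb E\,m^N((0,R])\to0$ for every $R<r$.

**Corollary 3.** Assume (A) and (B).

(a) If $s(x)\mu((x,r))\to0$ as $x\to r$, then $\mathbb E\,d(m^N,\nu)\le N^{-1/2+o(1)}$ and $\lambda_N-\lambda_0\le N^{-1+o(1)}$.

(b) If $r$ is an entrance boundary, that is, $\int_Is\,d\mu<\infty$, then $\mathbb E\,d(m^N,\nu)\le CN^{-1/2}\log N$ and $\lambda_N-\lambda_0\le C/N$.

The condition in (a) is the Kac–Krein criterion for discrete spectrum [10], so it follows from H1 by [7, Theorem 3.2]. It covers, for example, the Ornstein–Uhlenbeck process.

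Part (b) covers both applications in [16], now without truncation. After the usual changes of variable, these are:

* the logistic Feller diffusion, with $q(x)=\frac1{2x}-a_1x+a_2x^3$ and $a_1,a_2>0$;
* the conditioned Wright–Fisher diffusion, with $q(x)=\frac{2-\cos x}{2\sin x}$ on $(0,\pi)$.

**Theorem 4 (Brunet–Derrida correction).** Let $q\equiv1$ on $(0,\infty)$, so that $\lambda_0=\frac12$ and $\nu(dx)=xe^{-x}dx$. As $N\to\infty$,
$$\lambda_N=\frac12+\frac{\pi^2+o(1)}{2\log^2N},\qquad \frac c{\log^2N}\le\mathbb E\,d(m^N,\nu)\le\frac C{\log^2N}.$$

Theorem 1 gives non-explosion for large $N$ for Bessel processes of every dimension $\delta\le0$. By [3], one can neither drop the restriction to large $N$ nor allow a stronger power singularity in (B). We do not optimize $N_0$. For drifts that violate (B), truncation works with no further hypothesis.

**Proposition 5.** Assume (A) and that $X$ has a QSD. For $0<a<b\le r$, let $\nu_{a,b}$ be the minimal QSD of $X$ killed on leaving $(a,b)$. Then $\nu_{a,b}\to\nu$ in total variation as $a\to0$ and $b\to r$, where $b=r$ is allowed.

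After translation, the process on $(a,r)$ always satisfies (B). So Theorem 2 and Proposition 5 together approximate the minimal QSD of every diffusion that satisfies (A) and has a QSD.

**Method and credit.** The main step shows that $m^N$ stochastically dominates, up to a small error, the QSD of the process reflected at $b$. The inequality $\lambda_N\ge\lambda_0$ then leaves no room for strict domination.

That inequality is Tough's observation [15], and it rests on the martingale of [16, 17]. We also use the path-switching argument of Karlin and McGregor [11]. Negative powers of an empirical mean appear as barriers for Brownian particles in [6]. Section 7 adapts the idea of confinement to a strip of width $\log N$ from [4, 2].

## 2. One-particle preliminaries

We assume (A) and (B) until Section 8. Choose $x_0\le\frac12$ with $b_0:=2x_0<r$, and $\beta\in[0,\frac12)$, $\kappa\ge0$, such that $-\beta\le xq(x)\le\kappa$ on $(0,b_0]$. For $y<x\le b_0$ we have $(y/x)^{2\kappa}\le s'(y)/s'(x)\le(x/y)^{2\beta}$. Hence, for $x\le b_0$,
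$$s(x)\ge cx^{1+2\kappa},\qquad e^{-2Q(x)}\le Cx^{-2\kappa},\qquad\int_0^xs\,d\mu\le Cx^2.\tag{1}$$

Put $\gamma=\frac12-\beta$ and $p=2+2\kappa$. Fix a smooth $\rho:I\to(0,1]$ with $0\le\rho'\le1$, equal to $x$ on $(0,x_0]$ and constant on $[b_0,r)$. Since $Lx^a=ax^{a-2}\big(\frac{a-1}2-xq(x)\big)$,
$$L\rho^\gamma\le-\tfrac{\gamma^2}2\rho^{\gamma-2}+C\rho^\gamma,\qquad L\rho^p\ge-C\rho^p\qquad\text{on }I.\tag{2}$$

For $b\in[b_0,r)$, let $P^b_t$ be the semigroup of the diffusion killed at $0$ and reflected at $b$. It is symmetric on $L^2((0,b),\mu)$, with Dirichlet form $\int\dot u^2ds$ and core $C_c^\infty((0,b])$. Its Green kernel $s(x\wedge y)$ has finite trace, and its principal eigenfunction is $\varphi_{\Lambda_b}$. We write
$$\Lambda=\Lambda_b,\qquad f(x)=f_b(x)=\varphi_\Lambda(x\wedge b),\qquad F=f(b),\qquad\nu_b=\Lambda f\,1_{(0,b)}\,\mu.$$
**Constants never depend on $b$ or $N$.**

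We have $\dot f(x)=\Lambda\int_x^bf\,d\mu$ for $x\le b$. So $\nu_b$ is a probability measure, and by symmetry $\nu_bP^b_t=e^{-\Lambda t}\nu_b$. The function $f$ is $C^1$, nondecreasing and concave in $s$, and $Lf\ge-\Lambda f$. The function $\varphi$ is positive and concave in $s\in(0,\infty)$, strictly concave unless $\varphi=s$. Hence $0<\dot\varphi\le\varphi/s\le1$.

Consider the Wronskian identity
$$(\dot\varphi_\lambda\varphi_{\lambda'}-\dot\varphi_{\lambda'}\varphi_\lambda)(x)=(\lambda'-\lambda)\int_0^x\varphi_\lambda\varphi_{\lambda'}\,d\mu.$$
Taking $x=b$ and $\lambda'=\Lambda_b$ shows that $\Lambda_b>\lambda_0$ and that $\Lambda_b$ decreases in $b$. Its limit $\lambda$ satisfies $\varphi_\lambda\ge0$, hence $\varphi_\lambda>0$, on $I$. Thus $\Lambda_b\downarrow\lambda_0$ and $f_b\to\varphi$ pointwise.

The identity also shows that $f\ge f_{b_0}$ and that $f/\varphi$ is nonincreasing. With (1) and concavity, we get
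$$c'\rho^p\le c\,(s\wedge s(b_0))\le f\le\varphi\le s,\qquad\Lambda-\lambda_0=\frac{\dot\varphi(b)F}{\int_0^bf\varphi\,d\mu}\le C\frac{\varphi(b)^2}{s(b)}.\tag{3}$$
In particular $c\le F\le\varphi(b)$. If $\lambda_0>0$, then $\nu$ stochastically dominates $\nu_b$, because $d\nu_b/d\nu$ is nonincreasing. Finally, Itô's formula gives
$$P_1\varphi\le e^{-\lambda_0}\varphi,\qquad P_1f\ge e^{-\Lambda}f,\qquad\theta\ge P_1f/F\ge cf/F.\tag{4}$$
Taking $b=b_0$ yields $\theta\ge c\rho^p$.

## 3. A Lyapunov function, and proof of Theorem 1

For a configuration $\mathbf x$, write $m$ for its empirical measure. Let $\mathcal L=\sum_iL_{x_i}$. If exactly one coordinate $x_i$ is $0$, let
$$\mathcal K\Phi(\mathbf x)=\frac1{N-1}\sum_{j\ne i}\big[\Phi(\mathbf x^{i\leftarrow j})-\Phi(\mathbf x)\big],$$
where $\mathbf x^{i\leftarrow j}$ has $x_i$ replaced by $x_j$. The law of $\tau$ has no atoms, so almost surely there is no simultaneous killing and no jump at a given time.

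Our functions $\Phi\ge0$ will be $C^1$ with locally Lipschitz derivatives, and continuous up to the configurations with one zero coordinate. Suppose that $\mathcal L\Phi\le a_+-a_-$ and $\mathcal K\Phi\le\epsilon_N(a'_+-a'_-)$, with all four functions nonnegative. Itô's formula between jumps, localization and Fatou's lemma give
$$\mathbb E_{\mathbf x}\Big[\Phi(\mathbf X_t)+\int_0^t(a_-\,du+a'_-\,dJ_u)\Big]\le\Phi(\mathbf x)+\mathbb E_{\mathbf x}\int_0^t(a_+\,du+a'_+\,dJ_u).\tag{5}$$
The integrands are evaluated at $\mathbf X_{u-}$. Until non-explosion is proved, $t$ is to be replaced by its minimum with the $n$th jump time.

Put $D=m(\rho^p)\in(0,1]$ and $N_0=\lceil(192p^2/\gamma^2)^{p/2}\rceil$.

**Lemma 6.** Let $w:I\to[0,1]$ be $C^2$ and nondecreasing, with $w(0+)=0$ and $Lw\le0$. Define
$$V=m(\rho^\gamma)^{1/8}\,(1+m(w))^{1/8}\,D^{-3}.$$
Then $D^{-2}\le V\le2D^{-3}$. For $N\ge N_0$, with $C$ independent of $w$,
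$$\mathcal KV\le-\frac V{2(N-1)},\qquad\mathcal LV\le C-V-\frac1{16}V\,m(|Lw|).$$

*Proof.* The bounds on $V$ follow from $D\le m(\rho^\gamma)\le1$.

A jump onto particle $j$ multiplies $V$ by $(1+y_j)^{1/8}(1+y'_j)^{1/8}(1+z_j)^{-3}$. Here $y_j,y_j',z_j\ge0$, $\sum y_j=\sum z_j=1$ and $\sum y'_j\le1$. By the arithmetic–geometric mean inequality and convexity, this factor is at most
$$\Big(1+\frac{y_j+y'_j}8\Big)\Big(1-\frac{7z_j}8\Big)\le1+\frac{y_j+y_j'-7z_j}8.$$
Averaging over $j$ gives the bound on $\mathcal KV$.

Write $V=UD^{-3}$. The factor $U$ is a concave function of $(m(\rho^\gamma),m(w))$, so
$$\frac{\mathcal LU}U\le\frac{m(L\rho^\gamma)}{8\,m(\rho^\gamma)}-\frac{m(|Lw|)}{16}\le C-\frac{\gamma^2}{16}D^{-2/p}-\frac{m(|Lw|)}{16}.$$
We used (2) and Jensen's inequalities $m(\rho^{\gamma-2})\ge D^{(\gamma-2)/p}$ and $m(\rho^\gamma)\le D^{\gamma/p}$.

Since $p\ge2$, we have $\sum_i\rho(x_i)^{2p-2}\le(ND)^{2-2/p}$. Therefore
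$$\frac{\mathcal LD^{-3}}{D^{-3}}=-\frac{3m(L\rho^p)}D+\frac{6\sum_i(\rho^p)'(x_i)^2}{(ND)^2}\le C+6p^2(ND)^{-2/p}\le C+\frac{\gamma^2}{32}D^{-2/p}.$$
The cross term $\sum_i\partial_iU\,\partial_iD^{-3}$ is nonpositive. Hence
$$\mathcal LV+V+\tfrac1{16}Vm(|Lw|)\le V\big(C-\tfrac{\gamma^2}{32}D^{-2/p}\big).$$
The right side is negative for small $D$, and bounded above otherwise. ∎

By (5) and $\epsilon_N\le1/(N-1)$,
$$\mathbb E_{\mathbf x}\int_0^tV\Big[\big(1+\tfrac1{16}m(|Lw|)\big)du+\tfrac12dJ_u\Big]\le V(\mathbf x)+Ct.\tag{6}$$
Since $V\ge1$, the expected number of jumps before time $t$ is finite. **This proves non-explosion.** From now on $N\ge N_0$.

Let $Gk(x)=\int_Is(x\wedge y)k(y)\,\mu(dy)$, so that $LGk=-k$. For nonzero $k\ge0$ in $C_c(I)$, we may take $w=Gk/\int ks\,d\mu$ in Lemma 6.

**Lemma 7.** Every stationary system satisfies
$$\mathbb ED^{-2}\le C,\qquad\mathbb E\int_0^1D(\mathbf X_{t-})^{-2}dJ_t\le C,\qquad\mathbb Ee^{J_1/2}\le C.\tag{7}$$
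Moreover, for all Borel $k\ge0$,
$$\mathbb E\big[m^N(k)D^{-2}\big]\le C\int_Iks\,d\mu.\tag{8}$$

*Proof.* By (6) and stationarity, $\mathbb E[V\wedge M]\le\mathbb E[M\wedge(V/t+C)]$. Letting $t\to\infty$ and then $M\to\infty$ gives $\mathbb EV\le C$.

Now integrate (6) at $t=1$ against the invariant law. This gives the first two bounds in (7). With the above choice of $w$ it also gives (8) for $k\in C_c(I)$, and hence for all $k$, since (8) is an inequality between measures.

Finally, $\mathcal LV\le CV$ and $e^{\epsilon_N/2}(V+\mathcal KV)\le V$. So $e^{J_t/2-Ct}V(\mathbf X_t)$ is a supermartingale, which gives the last bound in (7). ∎

**End of the proof of Theorem 1.** Assume $\lambda_0>0$ and fix $N$. The transition kernel of $\mathbf X$ dominates the kernel $\bigotimes_iP_t(x_i,\cdot)$ of paths without jumps, which has a positive continuous density on $I^N$. So $\mathbf X$ is an irreducible T-process with an irreducible skeleton.

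By [13, Theorems 3.2 and 6.1], such a process converges in total variation to a unique invariant law if it is bounded in probability on average. This means that for each $\mathbf x$ and $\varepsilon>0$ there is a compact $K\subset I^N$ with $\limsup_t t^{-1}\int_0^t\mathbb P_{\mathbf x}(\mathbf X_u\notin K)\,du\le\varepsilon$. We check this condition.

By (6), with $w$ as above and $1\le V\le2D^{-3}$, every Borel set $E\subset I$ satisfies
$$\limsup_{t\to\infty}\frac1t\int_0^t\mathbb P_{\mathbf x}(\exists i:X^i_u\in E)\,du\le CN\int_Es\,d\mu.$$
This controls neighbourhoods of $0$. It also controls neighbourhoods of $r$ if $\int_Is\,d\mu<\infty$.

Suppose instead that $a_R:=\int_0^Rs\,d\mu\to\infty$ as $R\to r$. Since $\dot\varphi(x)\ge\lambda_0\int_x^r\varphi\,d\mu$, we have $\varphi(r-)\ge\lambda_0\int s\varphi\,d\mu=\infty$. Put
$$\chi=\frac{G1_{(0,R)}}{a_R},\qquad A=s(R),\qquad S=\sum_i\varphi(x_i),\qquad\Phi=\log\Big(1+\frac SA\Big)+\sum_i(1-\chi(x_i)).$$
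By concavity in $s$, we have $1\ge\chi\ge1\wedge(s/A)\ge1\wedge(\varphi/A)$. So $\sum_i\chi(x_i)\ge S/(A+S)$, and
$$\mathcal K\Phi\le\frac1{N-1}\Big(\frac S{A+S}-\sum_i\chi(x_i)\Big)\le0,\qquad\mathcal L\Phi\le-\frac{\lambda_0S}{A+S}+\frac N{a_R}.$$
By (5), the asymptotic mean fraction of time with $S\ge A$ is at most $2N/(\lambda_0a_R)$, which is small for $R$ near $r$. On $\{S<A\}$ all coordinates stay away from $r$. This completes the proof. ∎

## 4. The flux

The next lemma is essentially from [16, 17].

**Lemma 8.** For bounded continuous $g:I\to\mathbb R$,
$$\mathbb E_{\mathbf x}\big[e^{-J_1}m_1(g)\big]=m_0(P_1g),\qquad\operatorname{Var}_{\mathbf x}\big[e^{-J_1}m_1(g)\big]\le5\|g\|_\infty^2/N.$$
By monotone convergence, the identity also holds for all continuous $g\ge0$.

*Proof.* Let $v_t=P_{1-t}g$, which vanishes at $0$ for $t<1$. A jump multiplies $m_t(v_t)$ by $N/(N-1)$ in conditional mean, and multiplies $e^{-J_t}$ by $(N-1)/N$. So $e^{-J_t}m_t(v_t)$ is a bounded martingale.

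Its $(n+1)$th jump has size at most $2\|g\|_\infty N^{-1}(1-1/N)^n$. The squares of the jumps therefore sum to at most $4\|g\|^2_\infty/N$.

Its continuous bracket is at most $N^{-1}\int_0^1e^{-J_t}m_t((v_t')^2)\,dt$. This integral is the compensator of $e^{-J_t}m_t(v_t^2)$, so its mean is at most $\|g\|_\infty^2$. ∎

From here through Section 7, the system is stationary.

**Lemma 9.** (a) $\mathbb E|J_1+\log m_0(\theta)|\le C/\sqrt N$.

(b) Let $u>0$ be continuous with $P_1u\le e^{-\lambda_0}u$. Then $M_n=e^{\lambda_0n-J_n}m_n(u)/m_0(u)$ is a supermartingale, $\log M_n$ is integrable, and
$$\mathbb E[-\log M_n]=n(\lambda_N-\lambda_0).$$
In particular, $\lambda_N\ge\lambda_0$.

*Proof.* (a) Let $y=e^{-J_1}/m_0(\theta)$. By Lemma 8, (7) and $m_0(\theta)\ge cD$, we have $\mathbb E(y-1)^2\le C/N$. If $y\ge\frac12$, then $|\log y|\le2|y-1|$. The event $\{y<\frac12\}$ has probability at most $C/N$, and on it $|\log y|\le J_1$. Apply Cauchy–Schwarz and (7).

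(b) Lemma 8 gives the supermartingale property. Let $Y_n=\log m_n(u)$. Since $Y_n$ and $Y_0$ have the same law,
$$\mathbb E(Y_n-Y_0)^+=\mathbb E(Y_n-Y_0)^-.$$
To see this, truncate both variables to $[-K,K]$ and use monotone convergence. The left side is at most $\mathbb E[J_n+M_n]<\infty$. So $Y_n-Y_0$ is integrable with mean zero, which gives the formula. Taking $u=\varphi$, Jensen's inequality gives $\lambda_N\ge\lambda_0$. ∎

**Lemma 10.** We have
$$\lambda_N\le\Lambda+\frac1{2N}\,\mathbb E\frac{m^N(f'^2)}{m^N(f)^2}+\frac{CF}N\le\Lambda+\frac{C'F^2}N.\tag{9}$$

*Proof.* Let $\Phi=-\log(m(f)/F)\ge0$. It is integrable, since $m(f)\ge cD$ by (3). We have
$$\mathcal L\Phi\le\Lambda+\frac{m(f'^2)}{2Nm(f)^2}.$$
At a jump, put $z_j=f(x_j)/(Nm(f))$, so that $\sum z_j=1$. Since $\log(1+z)\ge z-z^2/2$,
$$\mathcal K\Phi\le-\frac{1-\frac12\max_jz_j}{N-1}\le\epsilon_N\Big(\frac F{2Nm(f)}-1\Big).$$
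The first inequality in (9) follows from (5), stationarity and (7).

For the second, use (8). By concavity $s\dot f\le f$, so
$$\int f'^2s\,d\mu=2\int\dot f^2s\,ds\le2\int f\dot f\,ds=F^2.\qquad∎$$

Lemmas 9 and 10 prove the flux bounds in Theorem 2(a).

**Proof of Theorem 2(b).** Here $\lambda_0=0$. Letting $N\to\infty$ and then $b\to r$ in (9) gives $\lambda_N\to0$. Hence
$$\mathbb Em^N(\theta)=\mathbb Ee^{-J_1}\ge e^{-\lambda_N}\to1.$$
Since $\theta\le\theta(R)<1$ on $(0,R]$, the claim follows. ∎

## 5. One-sided comparison with the reflected process

From now on $\lambda_0>0$. Then $c\le\Lambda\le C$, and $\nu_b(f)\ge c$ by (3). Also $\mu([x_0,r))<\infty$, because $\varphi$ is increasing and integrable.

We first build subsolutions that stay bounded for all times. Their boundedness prevents the particle errors from growing exponentially.

**Lemma 11.** Let $k:I\to[0,1]$ be continuous and nondecreasing. Put $g=k-\nu_b(k)$ and $v_t(x)=e^{\Lambda t}P^b_tg(x\wedge b)$. Then, for $t\ge0$:

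(a) $v_0\le g$, and $v_t\ge0$ on $[b,r)$;

(b) $|v_t|\le CF$;

(c) $P_1v_t\ge e^{-\Lambda}v_{t+1}$;

(d) $\int_0^b|v_t|\,s\,d\mu\le Cs(b)e^{-ct/F}$.

Moreover, $\nu_b(\theta)\ge e^{-\Lambda}$.

*Proof.* (a) The inequality $v_0\le g$ is clear. Run independent reflected diffusions $Z$ and $Z'$ from $x\le b$ and from $b$. Consider $k(Z'_t)-k(Z_t)$ on the event that both survive to time $t$. Paths that have met contribute zero to its expectation, by the strong Markov property and symmetry. Paths that have not met contribute a nonnegative amount. Thus
$$P_t^bk\le\alpha(t)\,P_t^b1\quad\text{on }(0,b],\qquad\text{where }\alpha(t)=\frac{P^b_tk(b)}{P_t^b1(b)}.$$
Applying $P^b_u$ and evaluating at $b$ gives $\alpha(t+u)\le\alpha(t)$. Integrating against $\nu_b$ gives $\alpha(t)\ge\nu_b(k)$. Therefore
$$P_t^bg(b)=P^b_t1(b)\,\big(\alpha(t)-\nu_b(k)\big)\quad\text{is nonnegative and nonincreasing in }t.\tag{10}$$

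(b) For $k=f/F$, the inequality $\alpha(t)\ge\nu_b(k)$ reads $e^{\Lambda t}P_t^b1(b)\le F/\nu_b(f)\le CF$. For any $k$ we have $|P_t^bg|\le P^b_t1\le P^b_t1(b)$, and (b) follows.

(c) Let $h(t,x)=P^b_tg(x\wedge b)$. By parabolic regularity and the Neumann condition, for $t>0$ this function is $C^1$, has a locally Lipschitz space derivative, and vanishes at $0$. The quantity $(L-\partial_t)h$ is zero for $x<b$. For $x>b$ it equals $-\partial_th(t,b)$, which is nonnegative by (10).

So $h(t+1-u,X_u)1_{u<\tau}$, $0\le u\le1$, is a bounded submartingale. This proves (c). The same argument applies to $g=1$. It gives $\theta\ge P_1^b1$ on $(0,b]$, and hence $\nu_b(\theta)\ge e^{-\Lambda}$.

(d) We first bound the spectral gap of $P^b_t$. For $u\in C_c^\infty((0,b])$ and $\psi=u/f$, integration by parts gives
$$\mathcal E(u):=\int\dot u^2ds-\Lambda\int u^2d\mu=\int\dot\psi^2f^2ds.$$
By Cauchy–Schwarz, $\|u-\psi(x_0)f\|^2_{L^2((0,b),\mu)}\le K\mathcal E(u)$, where
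$$K=\int_0^bf(y)^2\Big|\int_{x_0}^yf^{-2}ds\Big|\,\mu(dy).$$
By (3), the part $y<x_0$ is at most $C\int_0^{x_0}s\,d\mu$. By Fubini, the remaining part is
$$\int_{x_0}^bf(x)^{-2}\Big(\int_x^bf^2d\mu\Big)ds(x)\le\frac F\Lambda\int_{x_0}^b\frac{\dot f}{f^2}\,ds\le\frac F{\Lambda f(x_0)}.$$
So $K\le CF$, and $\mathcal T_t=e^{\Lambda t}P_t^b$ has norm at most $e^{-t/K}$ on the orthogonal complement of $f$. Also, $\mathcal T_t$ is a contraction of $L^1(\nu_b)$.

For $\varepsilon\le x_0$, let $g_\varepsilon=g1_{[\varepsilon,b]}$. By (1),
$$\nu_b(|g-g_\varepsilon|)\le C\varepsilon^2,\qquad\|g_\varepsilon\|_{L^2(\mu)}\le C\varepsilon^{-\kappa}.$$
The orthogonal projection of $g_\varepsilon$ on $f$ is $f\,\nu_b(g_\varepsilon)/\nu_b(f)$. Its $L^1(\nu_b)$ norm is $|\nu_b(g_\varepsilon)|\le C\varepsilon^2$, because $\nu_b(g)=0$. Cauchy–Schwarz gives $\nu_b(|u|)\le\sqrt{\Lambda F}\,\|u\|_{L^2(\mu)}$ for every $u$. Therefore
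$$\nu_b(|\mathcal T_tg|)\le C\varepsilon^2+C\sqrt F\,\varepsilon^{-\kappa}e^{-t/K}.$$
With $\varepsilon=x_0e^{-t/((2+\kappa)K)}$, this is at most $C\sqrt Fe^{-ct/F}$. Finally, $s\le s(b)f/F$ on $(0,b)$ by concavity, and (d) follows. ∎

Put
$$\eta=\frac{F^4\log(N+s(b))}{\sqrt N}.$$

**Proposition 12.** Let $k:I\to[0,1]$ be continuous and nondecreasing, or let $k=1_{(x,r)}$. Then
$$\mathbb E\big(m^N(k)-\nu_b(k)\big)^-\le\mathbb E\,\frac{\big(m^N(k)-\nu_b(k)\big)^-}{m^N(\theta)}\le C\eta.$$

*Proof.* The first inequality holds because $\theta\le1$. For the second, Fatou's lemma lets us assume that $k$ is continuous.

Fix an integer $T$. For $0\le n\le T$, set
$$g_n=v_{T-n},\qquad R_n=\frac{m_n(g_n)}{m_n(f)},\qquad D_n=D(\mathbf X_n).$$
For $n<T$, define $\xi$ and $\xi'$ by
$$e^{-(J_{n+1}-J_n)}m_{n+1}(g_{n+1})=m_n(P_1g_{n+1})+\xi,$$
$$e^{-(J_{n+1}-J_n)}m_{n+1}(f)=m_n(P_1f)+\xi'.$$
By Lemmas 8 and 11(b), their second moments given $\mathbf X_n$ are at most $CF^2/N$. Dividing the two equations and rearranging,
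$$R_{n+1}=\frac{m_n(P_1g_{n+1})}{m_n(P_1f)}+\frac{\xi-R_{n+1}\xi'}{m_n(P_1f)}.$$

We have $P_1g_{n+1}\ge e^{-\Lambda}g_n$ and $P_1f\ge e^{-\Lambda}f$. So the negative part of the first term is at most $R_n^-$.

For the second term, use $m_n(P_1f)\ge cD_n$ and $|R_{n+1}|\le CF/D_{n+1}$. Cauchy–Schwarz and (7) then give
$$\mathbb ER_{n+1}^-\le\mathbb ER_n^-+CF^2/\sqrt N.$$

By (8) and Lemma 11(a),(d),
$$\mathbb ER_0^-\le C\int v_T^-\,s\,d\mu\le Cs(b)e^{-cT/F}.$$
Take $T=\lceil C_1F\log(N+s(b))\rceil$, with $C_1$ so large that this is at most $C/N$. Summing over $n$ gives $\mathbb ER_T^-\le C\eta/F$.

Finally, $m_T(k)-\nu_b(k)\ge m_T(v_0)$, and $m_T(\theta)\ge c\,m_T(f)/F$ by (4). Stationarity completes the proof. ∎

## 6. Proofs of Theorem 2(a) and Corollary 3

**Proof of Theorem 2(a).** Let $y=m^N(\theta)\in(0,1]$ and $y_b=\nu_b(\theta)\ge e^{-\Lambda}$. By Lemma 9,
$$\mathbb E\log(y/y_b)\le\Lambda-\lambda_N+C/\sqrt N\le\Lambda-\lambda_0+C/\sqrt N.$$
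On the other hand,
$$\log\frac y{y_b}\ge\frac{y-y_b}y\ge(y-y_b)^+-\frac{(y-y_b)^-}y.$$
Proposition 12 with $k=\theta$ therefore gives $\mathbb E(y-y_b)^+\le\Lambda-\lambda_0+C\eta$.

Now
$$d(m^N,\nu_b)=y-y_b+2\int\big(m^N((x,r))-\nu_b((x,r))\big)^-d\theta(x).$$
Applying Proposition 12 to indicators, we obtain $\mathbb E\,d(m^N,\nu_b)\le\Lambda-\lambda_0+C\eta$.

Since $\nu$ dominates $\nu_b$,
$$d(\nu_b,\nu)=\nu(\theta)-\nu_b(\theta)\le e^{-\lambda_0}-e^{-\Lambda}\le\Lambda-\lambda_0.$$
The triangle inequality and $F\le\varphi(b)$ give the stated bound. For convergence, let $N\to\infty$ and then $b\to r$. ∎

**Proof of Corollary 3.** Both hypotheses imply $\lambda_0>0$, by the criterion in §1.1. For large $N$, choose $b$ with $s(b)=N$. By Theorem 2 and (3),
$$\lambda_N-\lambda_0\le C\varphi(b)^2/N,\qquad\mathbb E\,d(m^N,\nu)\le C\varphi(b)^4N^{-1/2}\log N.$$
It remains to bound $\varphi$. We bound $f_b$ uniformly over all $b\ge b_0$, and then let $b\to r$.

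(a) Fix $a\in(0,1)$ and $\varepsilon=a(1-a)/(2\Lambda_{b_0})$. Choose $R$ such that $s(x)\mu((x,r))\le\varepsilon$ for $x\ge R$. Integration by parts gives $\int_x^rs^ad\mu\le\varepsilon s(x)^{a-1}/(1-a)$ for such $x$.

Let $M=\sup_{[R,r)}f/s^a<\infty$. Then $\dot f\le\Lambda M\varepsilon s^{a-1}/(1-a)$ on $[R,r)$, and so $f\le s(R)+\frac12Ms^a$ there. Hence $M\le2s(R)^{1-a}$. Thus $\varphi\le C_as^a$ near $r$, for every $a\in(0,1)$.

(b) Choose $R$ with $\Lambda_{b_0}\int_R^rs\,d\mu\le\frac12$. Then
$$F=\Lambda\int_0^bsf\,d\mu\le\Lambda_{b_0}\int_0^Rs^2d\mu+F/2.$$
So $\varphi$ is bounded. ∎

## 7. Constant drift: proof of Theorem 4

Take $Q(x)=x$, write $\ell=\log N$, and let $N$ be large. Here $s(x)=(e^{2x}-1)/2$ and $\varphi(x)=xe^x$. For $x\le b$,
$$f(x)=e^x\frac{\sin\omega_bx}{\omega_b},\qquad\text{where }\omega_bb=\pi-\arctan\omega_b.$$
Consequently
$$\Lambda_b=\frac{1+\omega_b^2}2\le\frac12+\frac{\pi^2}{2b^2},\qquad F=\frac{e^b}{\sqrt{1+\omega_b^2}}.$$

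**Step 1: upper bound on the flux.** Let $b\ge\pi$, so that $\omega_b\le1$. By concavity, $\sin(\omega_bx)/\omega_b\ge\frac12$ on $[1,b]$. Hence on $(0,b)$ we have $0\le f'\le f+e^x\le3(1+f)$, and so $f'^2\le18(1+Ff)$.

The first inequality in (9), with (7), now gives $\lambda_N\le\Lambda_b+Ce^b/N$. Taking $b=\ell-3\log\ell$,
$$0\le\lambda_N-\frac12\le\frac{\pi^2}{2\ell^2}+\frac{C\log\ell}{\ell^3}.\tag{11}$$

**Step 2: the number of jumps is nearly deterministic.** From now on take $b=\ell/10$. Then $\eta\le C\ell^5N^{-1/10}$ and $\Lambda-\frac12\le C/\ell^2$.

With $y,y_b$ as in Section 6, we have $-\log y\le\Lambda+(y-y_b)^-/y$. Lemma 9(a) and Proposition 12 give $\mathbb E(J_1-\Lambda)^+\le C\eta$. Since $\mathbb EJ_1\ge\frac12$, it follows that
$$\mathbb E|J_1-\tfrac12|\le2\,\mathbb E(J_1-\tfrac12)^+\le C/\ell^2.\tag{12}$$

**Step 3: the front barely moves.** Put
$$S_n=\sum_ie^{X^i_n},\qquad Y_n=\log S_n,\qquad M_n=e^{n/2-J_n}S_n/S_0,\qquad T=\lfloor\ell^{5/2}\rfloor.$$
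Lemma 9(b) applies with $u(x)=e^x$. So $M$ is a supermartingale, $-\log M$ is a submartingale, and
$$\mathbb E[-\log M_T]=T(\lambda_N-\tfrac12),\qquad\mathbb E(\log M_T)^+\le1.\tag{13}$$
By (11), $\mathbb E(-\log M_T)^+\le C\sqrt\ell$. The maximal inequalities for $-\log M$ and for $M$ show that $\max_{n\le T}|\log M_n|/\ell\to0$ in probability. By (12) and stationarity, $\mathbb E\max_{n\le T}|J_n-n/2|\le C\sqrt\ell$.

Fix $\varepsilon>0$, and let $\sigma$ be the first integer $n$ with $|Y_n-Y_0|>\varepsilon\ell$. Since $Y_n-Y_0=\log M_n+J_n-n/2$,
$$\mathbb P(\sigma\le T)\to0.\tag{14}$$

**Step 4: the cost of confinement.** Consider the window
$$W=[Y_0-(1+2\varepsilon)\ell,\ Y_0+\varepsilon\ell].$$
For $n<\sigma$, no particle lies above $W$. The particles below $W$ contribute at most $N^{-2\varepsilon}S_0\le N^{-\varepsilon}S_n$ to $S_n$.

Enlarge $W$ by $\varepsilon\ell$ on each side. This gives an interval $[a,a+\pi/\omega]$ with
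$$\omega=\frac\pi{(1+5\varepsilon)\ell}.$$
Let $\zeta(x)=\sin(\omega(x-a))$ on this interval, and $\zeta=0$ elsewhere on $\mathbb R$. Then $\zeta\ge c_\varepsilon>0$ on $W$. Put $h(x)=e^x\zeta(x)$ and $H_n=\sum_ih(X_n^i)$. The function $h$ is determined by $\mathbf X_0$, and
$$\tfrac12c_\varepsilon S_n\le H_n\le S_n\qquad(n<\sigma).\tag{15}$$

Ignoring the killing and shifting the Gaussian,
$$P_1h(x)\le\mathbb Eh(x-1+B_1)=e^{x-1/2}\,\mathbb E\zeta(x+B_1).$$
For $x\in W$, comparison with the untruncated sine gives
$$\mathbb E\zeta(x+B_1)\le e^{-\omega^2/2}\zeta(x)+\mathbb P(|B_1|>\varepsilon\ell)\le e^{-\omega^2/2}\zeta(x)+N^{-\varepsilon}.$$
For $x$ below $W$, we use $\zeta\le1$. Hence, for $n<\sigma$ and with $\delta=C_\varepsilon N^{-\varepsilon}$,
$$\sum_iP_1h(X^i_n)\le e^{-1/2}\big(e^{-\omega^2/2}H_n+2N^{-\varepsilon}S_n\big)\le e^{-(1+\omega^2)/2+\delta}H_n.$$

By Lemma 8, the process
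$$Z_n=e^{((1+\omega^2)/2-\delta)n-J_n}\frac{H_n}{S_0}=e^{(\omega^2/2-\delta)n}M_n\frac{H_n}{S_n},$$
stopped at $\sigma$, is a nonnegative supermartingale with $Z_0\le1$. So $\mathbb P(Z_{T\wedge\sigma}\ge\ell)\le1/\ell$. By (14) and (15), with probability $1-o(1)$,
$$-\log M_T\ge\Big(\frac{\omega^2}2-\delta\Big)T-\log\frac{2\ell}{c_\varepsilon}=(1-o(1))\frac{\omega^2T}2.$$
The last equality holds because $\omega^2T$ is of order $\sqrt\ell$.

Now (13) gives $T(\lambda_N-\frac12)\ge(1-o(1))\omega^2T/2-1$. Therefore
$$\liminf_{N\to\infty}\ell^2\big(\lambda_N-\tfrac12\big)\ge\frac{\pi^2}{2(1+5\varepsilon)^2}.$$
Letting $\varepsilon\to0$ and using (11) proves the flux asymptotics.

**Step 5: the distance to $\nu$.** The upper bound is Theorem 2 with $b=\ell/10$.

For the lower bound, recall that $\nu(\theta)=e^{-1/2}$ and $|\nu(\theta)-y|\le d(m^N,\nu)\le1$. By Lemma 9(a),
$$\lambda_N-\frac12-\frac C{\sqrt N}\le\mathbb E\log\frac{\nu(\theta)}y\le\mathbb E\,\frac{d(m^N,\nu)}y.$$
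If $y\ge y_b/2$, then $1/y\le C$. If $y<y_b/2$, then $1/y\le C(y-y_b)^-/y$. By Proposition 12, the right side is thus at most $C\,\mathbb E\,d(m^N,\nu)+C\eta$. Since $\eta=o(\ell^{-2})$, Step 4 gives $\mathbb E\,d(m^N,\nu)\ge c/\ell^2$. ∎

## 8. Proof of Proposition 5

Assumption (B) is not used here. Let $\lambda_{a,b}$ be the bottom of the Dirichlet spectrum on $(a,b)$. By the variational formula, $\lambda_{a,b}\downarrow\lambda_0$ as $(a,b)\uparrow I$.

The measure $\nu_{a,b}$ is proportional to $\psi\mu$, where $\psi=\psi_{a,b}$ vanishes outside $(a,b)$ and solves
$$\psi(x)=s(x)-s(a)-\lambda_{a,b}\int_a^x(s(x)-s(y))\,\psi(y)\,\mu(dy),\qquad a<x<b.$$
In particular, $0\le\psi\le s$. The $n$th term of the Picard series of this equation is bounded by $s(x)\big(\lambda_{a,b}\int_0^xs\,d\mu\big)^n/n!$. Passing to the limit term by term gives $\psi_{a,b}\to\varphi$ pointwise.

It remains to find an integrable majorant. Fix $a_0<a_1$ in $I$ and let $\psi_0=\psi_{a_0,r}$. This function is $\mu$-integrable, since $\lambda_{a_0,r}\ge\lambda_0>0$.

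Let $a<a_0<a_1<b<r$. The Wronskian $\dot\psi\psi_0-\psi\dot\psi_0$ is monotone on $(a_0,b)$, because its $\mu$-derivative is $(\lambda_{a_0,r}-\lambda_{a,b})\psi\psi_0$. It is nonpositive at both endpoints. So $\psi/\psi_0$ is nonincreasing on $(a_0,b)$, and
$$\psi_{a,b}\le s\,1_{(0,a_1)}+\frac{s(a_1)}{\psi_0(a_1)}\,\psi_0\,1_{[a_1,r)}.$$
Letting $b\uparrow r$ extends this bound to $b=r$. Dominated convergence gives $\psi_{a,b}\to\varphi$ in $L^1(\mu)$, which proves the proposition. ∎
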